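\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\lw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
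\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}

\title{Twisted commutative algebras of quadratic growth are noetherian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a finitely generated twisted commutative algebra over a field of characteristic zero. We prove that $A$ is noetherian if the Krull dimension of $A(\bk^{n|n})$ grows at most quadratically in $n$. The generators of $A$ may have any degree. We also show that the $i$th syzygies of a finitely generated $A$-module lie in degrees bounded linearly in $i$. In particular, a variety of tensors of any order that is parametrized by a fixed number of vectors and matrices has its ideal generated in degrees bounded independently of the number of variables.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Throughout, $\bk$ is a field of characteristic zero. This paper is about sequences of commutative rings whose $n$th member carries an action of $\GL_n$, and about whether Hilbert's basis theorem holds for such a sequence uniformly in $n$. The following is a typical consequence of our results.

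\begin{theorem}[Bounded degree of equations]\label{intro:equations}
Let $P$ be a finite direct sum of Schur functors of positive degree. Let $X_n\subset P(\bk^n)^*$ be reduced closed subvarieties such that pullback along each linear map $\bk^m\to\bk^n$ takes $X_n$ into $X_m$. Suppose that $\dim X_n=O(n^2)$. Then there is a constant $c$ such that, for all $i$ and $n$, the space $\Tor_i^{\Sym(P(\bk^n))}(\bk[X_n],\bk)$ lies in degrees at most $c(i+1)$. In particular, the ideals of the $X_n$ are generated in bounded degree.
\end{theorem}

Draisma's theorem \cite{draisma} gives equations of bounded degree that cut out $X_n$ as a set. To control the ideal, one needs noetherianity for modules.

A {\bf twisted commutative algebra} (tca) is a commutative algebra $A$ in the category of polynomial functors, and an {\bf $A$-module} is a module in that category. We allow $\mathbb{Z}/2$-graded multiplicity spaces, so exterior algebras are included. An algebra or module is {\bf finitely generated} if it is generated by a subfunctor of finite length. We call $A$ {\bf noetherian} if submodules of finitely generated $A$-modules are finitely generated. Whether every finitely generated tca is noetherian is a central problem in representation stability \cite{expos,NSS1,NSS2}. The case $A(V)=\Sym(V)$ is the noetherianity of $\mathrm{FI}$-modules.

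Polynomial functors can be evaluated on super vector spaces. We say that a finitely generated tca $A$ has {\bf quadratic growth} if the Krull dimension of $A(\bk^{n|n})$ is $O(n^2)$. This property passes to quotients, tensor products and finitely generated subalgebras. Our main theorem is as follows.

\begin{theorem}[The noetherianity theorem]\label{intro:main}
Let $A$ be a tca of quadratic growth, generated by a polynomial functor $P$ of finite length. Then $A$ is noetherian. Moreover, for each finitely generated $A$-module $M$ there is a constant $c$ such that $\Tor_i^{\Sym(P)}(M,\bk)$ has finite length and degree at most $c(i+1)$ for all $i\ge0$.
\end{theorem}

\subsection{Idea behind the proof}
By noetherian induction, we may assume that $A$ is a domain whose proper quotients satisfy the theorem. We may then work modulo torsion modules. For this we follow the pattern of Nagpal's work on $\mathrm{VI}$-modules \cite{nagpal}, and construct a categorical derivation $\Delta$ that lowers the degree of generation. We use $\Delta$ to show that the generic point of $A$ is a polynomial expression in linear and bilinear forms. The span of the bilinear forms becomes canonical on a canonical subspace of finite codimension.

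Two descent theorems turn this generic description into a statement about all modules. The first allows us to fix the canonical subspace. It rests on the fact that, for a suitable cohomology theory on a Grassmannian, an object of degree $n$ has cohomology only in degrees $O(\sqrt n)$.

The second is the key step. Consider the variety of squares $q^2$ of quadrics. It is a birational linear projection of the variety of tensors $q\otimes q$. The second variety is easier, because the general linear group of the space of quadrics acts on it. The projection is not finite, however, since an alternating form can have square zero. We show that noetherianity, together with linear bounds on syzygies, descends along such projections (Theorem~\ref{thm:birational}). The proof is a quantitative Artin--Rees argument, based on blowing up the diagonal. The linear bounds are needed in order to absorb the loss of $O(\sqrt n)$ in the other descent.

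\subsection{Some consequences of the noetherianity theorem}
Besides Theorem~\ref{intro:equations}, we obtain the following results.

\begin{theorem}[Subalgebras]\label{intro:subalgebras}
Let $Q$ be a polynomial functor of finite length and degree at most two. Then every finitely generated subalgebra of $\Sym(Q)$ is noetherian.
\end{theorem}

\begin{theorem}[The Artin--Rees lemma]\label{intro:artin-rees}
Let $I$ be an ideal in a tca of quadratic growth, and let $N\subset M$ be finitely generated modules. Then there is a $c$ such that $N\cap I^bM=I^{b-c}(N\cap I^cM)$ for all $b\ge c$.
\end{theorem}

Theorem~\ref{intro:equations} applies, for fixed $r$ and $d$, to the closure of the set of forms $q_1^d+\cdots+q_r^d$ with the $q_i$ quadratic. It also applies to the affine variety of moments of order at most $d$ of mixtures of $r$ Gaussian distributions in $n$ dimensions, studied in \cite{AFS}. In both cases the prime ideal is generated in degrees bounded independently of $n$.

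\subsection{Relations to other works}
Noetherianity is known for tca's generated in degree one, and more generally for bounded tca's \cite{delta,expos}. It is known for the symmetric and exterior algebras on $\Sym^2V$ and on $\lw^2V$ by Nagpal, Sam and Snowden \cite{NSS1,NSS2}. Sam and Snowden \cite{sp} proved it for $\Sym(V\oplus\Sym^2V)$ and $\Sym(V\oplus\lw^2V)$. See \cite{DL} for a recent summary. All these algebras have quadratic growth. In characteristic two there is a counterexample generated in degree two \cite{ganapathy}.

Several ideas below are borrowed. The strategy of combining generic modules with finiteness of $\Tor$ comes from \cite{NSS1}. We use Snowden's theory of prime ideals \cite{spectrum}, which builds on \cite{draisma}, and his shift theorem for modules \cite{stable}. Proposition~\ref{prop:T-free} adapts the criterion of Erman, Sam and Snowden for a ring to be polynomial \cite{ESS}. Descent from a Grassmannian is a variant of the Kempf--Lascoux--Weyman method \cite{weyman}, and its numerical input is a theorem of Raicu and Weyman \cite{RW}.

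\subsection{Further comments and questions}
We do not settle the noetherianity problem in general. The obstruction to our method can be seen for the quintics $q_1g_1+q_2g_2$, with $q_i$ quadratic and $g_i$ cubic. The pair $(g_1,g_2)$ can be changed by $(q_2\ell,-q_1\ell)$ for any linear form $\ell$, and this ambiguity survives on every subspace of finite codimension.

\begin{question}
Is every finitely generated tca of cubic growth noetherian?
\end{question}

Our constants come from a noetherian induction and are not explicit.

\begin{question}
What is the optimal slope of the linear bound in Theorem~\ref{intro:main}?
\end{question}

\subsection{Outline of the paper}
Section~\ref{sec:overview} fixes terminology and collects the formal parts of the induction. Section~\ref{sec:generic} describes the generic structure of a domain. The two descent theorems are in \S\ref{sec:descent}. We prove Theorem~\ref{intro:main} in \S\ref{sec:main}, and deduce its consequences in \S\ref{sec:consequences}.

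\section{Overview of twisted commutative algebras}\label{sec:overview}

\subsubsection*{Notation}
All vector spaces are $\mathbb{Z}/2$-graded. Elements are homogeneous for parity, and we suppress the signs that come from the sign rule. A polynomial functor is a direct sum of Schur functors $\bS_\lambda$ and their parity shifts. Recall that $\bS_\lambda(\bk^{r|s})$ is nonzero exactly when $\lambda_{r+1}\le s$, and that the nonzero ones are distinct absolutely irreducible representations of $\GL_{r|s}$ \cite[\S3.2]{CW}.

We write $\bV$ for the identity functor, and put $\VV=\bk^{\infty|\infty}$. Subfunctors of $M$ correspond to $\gl(\VV)$-submodules of $M(\VV)$. We write $\langle m\rangle$ for the subfunctor generated by $m$. The letters $U$ and $V$ denote finite dimensional spaces. The {\bf shift} of $M$ by $U$ is $\Sigma^UM(V)=M(U\oplus V)$.

A tca is {\bf standard} if it has an additional grading, called {\bf weight}, such that $A_0=\bk$ and $A$ is generated by a finite length piece $A_1$. Until the last proof in \S\ref{sec:main}, the word ``algebra'' means standard tca unless we say otherwise, and modules and ideals are graded by weight. The word ``degree'' refers to the degree of a polynomial functor.

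\subsection{Domains}
An ideal is {\bf prime} if it is proper and contains one of two subfunctors whenever it contains their product. It is {\bf radical} if it contains a subfunctor whenever it contains a power of that subfunctor. A {\bf domain} is an algebra whose zero ideal is prime. The ring $C(\VV)$ attached to a domain $C$ usually has nilpotent elements.

\begin{proposition}[Snowden]\label{prop:snowden}
Let $A$ be any tca.
\begin{enumerate}
\item If $G\subset A$ has finite length and all elements of $G(\VV)$ are nilpotent, then $G^n=0$ for some $n$.
\item If $A$ is finitely generated, its radical ideals satisfy the ascending chain condition.
\item Let $M$ be an $A$-module. If $h\in A(\VV)$ is even, $m\in M(\VV)$ and $hm=0$, then $\langle h^n\rangle\langle m\rangle=0$ for some $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
When the multiplicity spaces are even, (a) is in \cite[\S3]{spectrum} and (b) is the last theorem of \cite[\S1.3]{spectrum}. In general, pass to the subalgebra with even multiplicity spaces. It contains the square of every odd subfunctor, and it is finitely generated if $A$ is.

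Part (c) is proved as in \cite[\S2.5]{spectrum}. The Leibniz rule gives $h^{r+1}\xi_1\cdots\xi_rm=0$ for $\xi_i\in\gl(\VV)$. So some $h^n$ kills a copy $m'$ of $m$ written in basis vectors that do not occur in $h$. The element $h^n\otimes m'$ generates $\langle h^n\rangle\otimes\langle m\rangle$.
\end{proof}

A module over a domain is {\bf torsion} if each finite length subfunctor is killed by a nonzero ideal.

\subsection{Tame modules}
For a map $P\to A_1$, let $\rH_i(P;M)$ be the homology of the Koszul complex $\lw^\bullet P\otimes M$. We call an $A$-module $M$ {\bf tame} if it is finitely generated and there is a $c$ such that
\[ \rH_i(A_1;M)_w=0\qquad\text{for all } i\ge0 \text{ and } w>c(i+1). \]
We call $A$ tame if all its finitely generated modules are tame.

Adding redundant generators $P'$ of finite length tensors the Koszul homology with $\lw P'$. So tameness of $M$ does not depend on whether we regard it as a module over $A$ or over an algebra surjecting onto $A$. Tame modules are finitely presented, and remain tame after tensoring with a functor of finite length. If two terms of a short exact sequence are tame, so is the third. In particular, over a tame algebra, graded submodules of finitely generated modules are finitely generated.

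An algebra generated in degree zero is tame. Indeed, a finitely generated module has a finite filtration on whose quotients the odd generators act by zero, and Hilbert's syzygy theorem applies to these quotients.

\begin{lemma}\label{lem:partial}
Let $M$ be tame, and write $A_1=P'\oplus P''$. Suppose that $M$ has a second grading, for which $P'$ has grade one and $P''$ has grade zero. Then there is a $c$ such that $\rH_i(P';M)$ vanishes in grades greater than $c(i+1)$.
\end{lemma}

\begin{proof}
The minimal bigraded free resolution of $M$ over $\Sym(A_1)$ shows that $\rH_i(P';M)$ is a subquotient of $\rH_i(A_1;M)\otimes\Sym(P'')$. On $\rH_i(A_1;M)$ the grade is at most the weight plus a constant.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $C$ be a domain and $\Lambda$ an algebra, and put $A=C\otimes\Lambda$. Suppose that $(C/I)\otimes\Lambda$ is tame for every nonzero ideal $I$. Call an $A$-module torsion if it is torsion over $C$.
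\begin{enumerate}
\item Let $M\to N$ be a map of $A$-modules with torsion kernel and cokernel. If $M$ is finitely generated and $N$ is tame, then $M$ is tame.
\item Let $\cN$ be a complex of $A$-modules in cohomological degrees $\ge0$, with weights bounded below. Suppose that its total cohomology has finite length in each weight, and that $\rH^j(\cN)$ is torsion for $j>0$. Suppose also that $\rH_i(A_1;\cN)$ vanishes for $i\ll0$ and lies in weights $O(|i|+1)$. Then $\rH^0(\cN)$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
By assumption, finitely generated torsion modules are tame.

(a) The cokernel is tame, and so the image is tame. The image is therefore finitely presented, and so the kernel is finitely generated and tame.

(b) Choose $j_0$ such that $\rH_{-j}(A_1;\cN)=0$ for $j>j_0$. If $\rH^j(\cN)_w\ne0$ for some $j>j_0$, take such a pair with $w$ minimal. Then $\rH^j(\cN)_w$ survives to $\rH_{-j}(A_1;\cN)$, a contradiction. So the cohomology of $\cN$ is bounded. If $\rH^j$ is the top cohomology, then $\rH^j/A_1\rH^j=\rH_{-j}(A_1;\cN)$ has finite length, and so $\rH^j$ is finitely generated. If $j>0$ it is tame, and the truncation $\tau_{<j}\cN$ satisfies the hypotheses again. Repeating this leaves $\rH^0(\cN)$.
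\end{proof}

\subsection{Models}
A {\bf three-sorted} algebra or module is one in the category of polynomial functors of three variables $V_1,V_2,V_3$. Its {\bf specialization} is obtained by putting
\[ V_1=V,\qquad V_2=\Sym^2V,\qquad V_3=\lw^2V. \]
Consider a standard three-sorted algebra that embeds, disregarding weights, in
\begin{equation}\label{eq:model}
R\otimes\Sym\big(Y\otimes(V_1\oplus V_2\oplus V_3)\big),
\end{equation}
where $R$ is any supercommutative $\bk$-algebra and $Y$ is finite dimensional. We call its specialization a {\bf model}.

Tensor products of models are models. Shifts of models are models, because $\Sym^2(U\oplus V)=\Sym^2U\oplus(U\otimes V)\oplus\Sym^2V$, and similarly for $\lw^2$. If $B$ is a model, so is the subalgebra of $B\otimes B$ generated by the elements $y\otimes1-1\otimes y$ with $y\in B_1$.

We call $A$ {\bf stably tame} if $A\otimes\Lambda$ is tame for every model $\Lambda$.

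\begin{lemma}\label{lem:devissage}
Consider one of the following properties of an algebra: it is tame; it is stably tame; all its shifts are stably tame. Suppose that each domain quotient of $A$ has the property provided that all of its proper quotients do. Then $A$ has the property.
\end{lemma}

\begin{proof}
If not, Proposition~\ref{prop:snowden}(b) lets us choose an ideal $I$, with maximal radical, such that $A/I$ lacks the property. It also shows that the radical of $I$ is the intersection of finitely many minimal primes $\mathfrak p_j$. These are graded, since the largest graded ideal inside a prime is prime. The proper quotients of $A/\mathfrak p_j$ have the property by the choice of $I$, and so $A/\mathfrak p_j$ has it.

In particular $A/\mathfrak p_j$ is tame, and so $\mathfrak p_j$ is finitely generated. Thus $I$ contains a finite product of the $\mathfrak p_j$. A finitely generated module over $\Sigma^U(A/I)\otimes\Lambda$ therefore has a finite filtration whose quotients are finitely generated modules over the algebras $\Sigma^U(A/\mathfrak p_j)\otimes\Lambda$. Hence $A/I$ has the property, a contradiction.
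\end{proof}

\section{The generic structure of a domain}\label{sec:generic}

In this section $C$ is a domain.

\subsection{Generic fibers}
By Proposition~\ref{prop:snowden}(c), an even element of $C(\VV)$ that is not nilpotent is a non-zerodivisor. Let $\cO$ be the ring obtained by inverting all such elements. It is local, and its maximal ideal $\fn$ is nil. Put $\kappa=\cO/\fn$ and
\[ M_\eta=\cO\otimes_{C(\VV)}M(\VV). \]
By Proposition~\ref{prop:snowden}(a), every nonzero ideal of $C$, graded or not, generates the unit ideal of $\cO$. Together with part (c), this shows that $M$ is torsion if and only if $M_\eta=0$.

Let $\fg$ be the direct sum of $\gl(\VV)$ and the line spanned by the weight derivation. It acts compatibly on $\cO$ and $M_\eta$.

\begin{proposition}\label{prop:free}
Let $M$ be finitely generated. Then $M_\eta$ is a free $\cO$-module. Every submodule $N\subset M$ contains a finitely generated submodule $N'$ with $N'_\eta=N_\eta$.
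\end{proposition}

\begin{proof}
For purely even $V$, let $\bar C(V)$ be the quotient of $C(V\otimes\bk^{1|1})$ by its nilradical, and let $\bar M(V)$ be the corresponding quotient of $M(V\otimes\bk^{1|1})$. The rings $\bar C(V)$ are integral domains. By the shift theorem \cite[\S3]{stable}, there are a space $U$, a nonzero $h\in\bar C(U)$ and a finite length functor $G$ such that
\begin{equation}\label{eq:shift}
\Sigma^U\bar M[1/h]\cong\Sigma^U\bar C[1/h]\otimes G.
\end{equation}
We recall the argument. Let $G'\oplus\bS_\lambda$ generate $\bar M$, with $\bS_\lambda$ of top degree. If no relation involves $\bS_\lambda$, a free summand splits off. Otherwise, polarizing such a relation gives $U$ and $h$ for which the generators $\bS_\lambda(V)$ of $\Sigma^U\bar M[1/h]$ are redundant. Either step lowers the number of generators of top degree, and so the process terminates.

By \eqref{eq:shift}, the maps $\kappa\otimes M(\bk^{n|n})\to\kappa\otimes M(\bk^{n+1|n+1})$ are injective for large $n$. Choose nested bases of these spaces, and lift them to elements $m_i$. The $m_i$ generate $M_\eta$, by Nakayama's lemma at each finite level.

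Suppose that $\sum a_im_i=0$, with the $a_i\in\cO$ not all zero. The ring $\cO$ has no nonzero proper $\gl(\VV)$-stable ideal. So there is a product $\xi=\xi_1\cdots\xi_r$ of elements of $\gl(\VV)$ such that some $\xi a_i$ lies outside $\fn$. Take $r$ minimal. The Leibniz rule gives $\sum(\xi a_i)m_i\in\fn M_\eta$, a contradiction. So the $m_i$ form a basis.

Now apply this to $M/N$. It shows that $N_\eta$ is a direct summand of $M_\eta$. By \eqref{eq:shift} for $M/N$, the kernel of $\bar M\to\overline{M/N}$ becomes finitely generated after shifting and localizing. So there is a finitely generated $N'\subset N$ with the same image as $N$ in $\kappa\otimes M_\eta$. The surjection $(M/N')_\eta\to(M/N)_\eta$ of free modules is an isomorphism modulo $\fn$, and hence is an isomorphism.
\end{proof}

By an {\bf object} we mean $M_\eta$ for a finitely generated $M$. A {\bf subobject} is a $\fg$-stable $\cO$-submodule. It is the generic fiber of its preimage in $M$. So subobjects and quotients of objects are objects, and all of them are free over $\cO$. The {\bf rank} of an object is the total number of elements in a basis.

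\begin{lemma}\label{lem:support}
Let $M$ and $N$ be objects, and let $S\subset M\otimes_\cO N$ be a subobject of finite rank. Then $S\subset M'\otimes N$ for a subobject $M'\subset M$ of finite rank. If $M=\cO\otimes\VV$, then $S=0$.
\end{lemma}

\begin{proof}
Let $M'$ be spanned by the elements $(1\otimes\varphi)s$, with $s\in S$ and $\varphi\in\Hom_\cO(N,\cO)$. Expanding generators of $S$ in a basis of $N$ shows that $M'$ is finitely generated and that $S\subset M'\otimes N$. It is $\fg$-stable by the Leibniz rule.

If $M=\cO\otimes\VV$, then $M'\subset\cO\otimes U$ for some $U$. Let $\sum a_ie_i\in M'$, and apply the matrix unit that sends $e_i$ to a basis vector outside $U$. The coefficient of that vector in the result is $a_i$, and so $a_i=0$.
\end{proof}

\subsection{The algebra of forms}
Let $\partial^nM(U)$ be the part of $M(U\oplus\bk^n)$ that has degree one in each basis vector of $\bk^n$. Then $\partial^nM$ is a $C$-module with an action of $S_n$, and it is finitely generated if $M$ is. Put
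\[ \cT(V)=\cO\otimes_{C(\VV)}C(\VV\oplus V),\qquad \cT(M)(V)=\cO\otimes_{C(\VV)}M(\VV\oplus V). \]
Thus $\cT$ is a tca over $\cO$, usually not finitely generated, and $\cT(M)$ is a $\cT$-module. The multilinear part of $\cT$ in degree $n$ is the object $\cT_n=(\partial^nC)_\eta$. Let $\cQ=\cT_+/\cT_+^2$, where $\cT_+$ is the part of positive degree, and let $\cQ_n$ be its multilinear part in degree $n$.

An element of $\cT_n$ defines an $n$-linear form on $\VV$ with values in $\cO$. The form determines the element, as one sees by evaluating it on basis vectors that do not occur in the element.

\begin{proposition}\label{prop:T-free}
Any section of $\cT_+\to\cQ$ induces an isomorphism $\Sym_\cO(\cQ)\to\cT$.
\end{proposition}

\begin{proof}
Fix $V$, and grade $\cT(V)$ by degree in $V$. A linear map $\gamma\colon V\to\VV$ gives an $\cO$-linear derivation $\delta_\gamma$ of $\cT(V)$ of degree $-1$. An element $f$ of positive degree killed by all $\delta_\gamma$ is zero. To see this, clear denominators, and let $\gamma$ identify $V$ with a space of unused basis vectors. Applying $\delta_\gamma$ and then the derivation given by $\gamma^{-1}$ multiplies $f$ by its degree.

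The module $\cQ(V)$ is free by Proposition~\ref{prop:free}. Let $x_i$ be lifts of a homogeneous basis. They generate $\cT(V)$. Suppose that they satisfy a nonzero homogeneous polynomial relation $G$, and take $G$ of least degree. Lift each $\delta_\gamma$ to a derivation of degree $-1$ of the free supercommutative algebra on the $x_i$. Then $\delta_\gamma G=0$ by minimality.

Let $e$ be the largest degree of a variable occurring in $G$. On polynomials in the variables of degree at most $e$, the derivation $\delta_\gamma$ commutes with $\partial/\partial x_i$ whenever $x_i$ has degree $e$. By repeatedly differentiating $G$ in such variables, we obtain a polynomial
\[ G'=a+\sum_{\deg x_i=e}a_ix_i, \]
where $a$ and the $a_i$ involve only variables of lower degree, and some $a_i$ is nonzero. All $\delta_\gamma$ kill $G'$ and the $a_i$. An $a_i$ of positive degree would thus be a relation of smaller degree than $G$. So the $a_i$ lie in $\cO$. But $G'$ is a relation too, and this contradicts the independence of the $x_i$ in $\cQ(V)$.
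\end{proof}

\begin{corollary}\label{cor:forms}
\begin{enumerate}
\item The rank of a subobject $F\subset\cT_n$ equals the rank over $\kappa$ of the matrix of values $f(w)$, where $f\in F$ and $w\in\VV^{\otimes n}$. If it is finite, a basis $f_i$ of $F$ admits elements $w_j\in\cO\otimes\VV^{\otimes n}$ with $f_i(w_j)=\delta_{ij}$.
\item If $C$ has quadratic growth, then $\cQ_3=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Since $F$ is a direct summand of $\cT_n$, it is enough to show that each $f\in\partial^nC(U)$ outside $\fn\cT_n$ has a value outside $\fn$. The free tca $\kappa\otimes\cT$ has no nilpotent subfunctors. By Proposition~\ref{prop:snowden}(a), some value $f(w)$ with $w\in V^{\otimes n}$ is not nilpotent in $\cT(V)$. It is then not nilpotent in $C(U\oplus V)$, and we can embed $U\oplus V$ in $\VV$.

(b) Otherwise some $\Sigma^UC$ contains a simple functor $G$ of degree three such that a basis of $G(V)$ maps to part of a basis of $\cQ(V)$. The even elements of this basis are algebraically independent. For $V=\bk^{n|n}$ their number grows like $n^3$.
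\end{proof}

\subsection{The difference functor}
For a $C$-module $M$, put
\[ \Theta M(U,V)=C(U)\otimes_{C(U\oplus V)}M(U\oplus V). \]
Let $\Delta^nM(U)$ be its multilinear part of degree $n$ in $V$, and write $\Delta=\Delta^1$. Thus $\Delta M$ is the cokernel of $\partial C\otimes_CM\to\partial M$. The diagonal $U\to U\oplus U$ gives a $C(U)$-linear map $M(U)\to\Theta M(U,U)$. We denote its component of degree $n$ in the second variable by
\[ \alpha_n\colon M\longrightarrow\Theta_nM=(\bV^{\otimes n}\otimes\Delta^nM)_{S_n}. \]

The following facts are immediate from the definition. The functor $\Delta^n$ is the $n$th iterate of $\Delta$. It is right exact, preserves torsion modules, and commutes with shifts and with extension of scalars. We have $\Delta(C\otimes G)=C\otimes\partial G$. So if $M$ is finitely generated, then $\Delta^nM$ is finitely generated and vanishes for large $n$. The functor $\Theta$ and the diagonal map are compatible with tensor products. In particular, $\Delta$ is a categorical derivation:
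\[ \Delta(M\otimes_CN)=(\Delta M\otimes_CN)\oplus(M\otimes_C\Delta N). \]
Finally, $\Delta$ passes to objects, and $\Delta\cQ_n=\cQ_{n+1}$. Indeed, both sides are the quotient of $\cT_{n+1}$ by all products.

\begin{proposition}\label{prop:delta}
Let $M$ be finitely generated.
\begin{enumerate}
\item The functor $\Delta$ is exact on objects.
\item If $\Delta M_\eta=0$, then $M_\eta$ has finite rank and $\cT(M)=\cT\otimes_\cO M_\eta$.
\item If $\Delta^{n+1}M_\eta=0$, then $\Delta^n(\alpha_n)_\eta$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $\cT_n\otimes M_\eta\to(\partial^nM)_\eta$ is injective. Indeed, suppose that $\sum f_im_i=0$, where the $m_i$ belong to a basis of $M_\eta$. Evaluating on vectors of $\VV$ shows that all values of all $f_i$ vanish. Part (a) follows from the case $n=1$ and the snake lemma, because $\partial$ and $\cT_1\otimes-$ are exact.

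In (b), there is a non-nilpotent $h\in C(U)$ that kills the part of $\Theta M(U,V)$ of positive degree in $V$. By the graded Nakayama lemma, $M(U)$ generates $M(U\oplus V)[1/h]$ for every $V$. Both assertions follow.

In (c), the derivation rule and the hypothesis identify $\Delta^n(\Theta_nM)_\eta$ with $\Delta^nM_\eta$, since all $n$ derivatives must fall on $\bV^{\otimes n}$. Under this identification $\Delta^n(\alpha_n)$ is induced by a diagonal map followed by a projection, and so it is the identity.
\end{proof}

We write $\cT_1^2=\cT_1\otimes\cT_1\subset\cT_2$ for the span of the products. If $L\subset\cT_1$ is a subobject, we write $(L)$ for the ideal of $\cT$ that it generates. Thus $(L)_2=L\otimes\cT_1+\cT_1\otimes L$.

\begin{proposition}\label{prop:splitting}
Suppose that $\cQ_3=0$. Then there are a subobject $L\subset\cT_1$ and an $S_2$-stable subobject $F\subset\cT_2/(L)_2$ such that $\Delta L=\Delta F=0$ and $F\to\cQ_2$ is an isomorphism.
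\end{proposition}

\begin{proof}
We have $\Delta^2\cT_1=\Delta\cQ_2=0$. Put $J=\Theta_1\cT_1=\VV\otimes\cQ_2$. Let $L$ and $N$ be the kernel and image of $\alpha_1\colon\cT_1\to J$. By Proposition~\ref{prop:delta}, we have $\Delta L=0$ and $\Theta_1N=J$. Put $M=\cT_2/(L)_2$, so that there is an exact sequence
\[ 0\to N\otimes N\to M\to\cQ_2\to0. \]
It gives $\Theta_2M=\Theta_2(N\otimes N)=J\otimes J$. The map $\alpha_2\colon M\to J\otimes J$ restricts to the inclusion on $N\otimes N$. So it induces a map
\[ \cQ_2\longrightarrow(J\otimes J)/(N\otimes N)\subset\big((J/N)\otimes J\big)\oplus\big(J\otimes(J/N)\big). \]
The source has finite rank, and the target has a tensor factor $\VV$. So this map vanishes by Lemma~\ref{lem:support}. Thus $\alpha_2$ is a retraction of $M$ onto $N\otimes N$, and we take $F$ to be its kernel.
\end{proof}

\subsection{Split domains}
We call $C$ {\bf split} if $\cQ_3=0$ and $\cT_2=\cT_1^2\oplus F$ for an $S_2$-stable subobject $F$. Assume that this holds, and let $F_+$ and $F_-$ be the symmetric and alternating parts of $F$. We have $\cQ_n=0$ for $n\ge3$. By Proposition~\ref{prop:T-free}, the tca $\cT$ is the specialization of
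\begin{equation}\label{eq:sorted}
\Sym_\cO\big((\cT_1\otimes V_1)\oplus(F_+\otimes V_2)\oplus(F_-\otimes V_3)\big),
\end{equation}
compatibly with the action of $\fg$.

The inclusion $V\subset\VV\oplus V$ embeds $C$ in $\cT$. Let $\hat C_1$ be the smallest three-sorted subfunctor over $\bk$ of \eqref{eq:sorted} whose specialization contains $C_1$. It has finite length, and so it involves only finitely many basis elements of $\cT_1$ and $F$. It therefore generates a model $\hat C$ with $C\subset\hat C\subset\cT$. The $\gl(\VV)$-invariants of weight one form a three-sorted subfunctor, and so they contain $\hat C_1$. Hence $\hat C$ is graded by weight and consists of $\gl(\VV)$-invariants.

Similarly, let $M$ be finitely generated with $\Delta M_\eta=0$. Then $\cT(M)=\cT\otimes M_\eta$ is three-sorted. Let $\hat M$ be the three-sorted $\hat C$-submodule generated by the image of $M$. It is finitely generated, and it consists of $\gl(\VV)$-invariants.

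\begin{proposition}\label{prop:hull}
The map $M\to\hat M$ has torsion kernel and cokernel. In particular, $I\hat C_1\subset C$ for some nonzero ideal $I$ of $C$.
\end{proposition}

\begin{proof}
The kernel of $M\to\cT(M)$ is the torsion submodule, so we may assume that $M$ is torsion-free. Let $y\in(\partial^nM)_\eta$ be $\gl(\VV)$-invariant and homogeneous for weight. The elements $a\in C(\VV)$ with $ay\in\partial^nM(\VV)$ define a nonzero ideal $I$, and $a\mapsto ay$ is a map of modules $\psi\colon I\to\partial^nM$. Choose a non-nilpotent $h\in I(U)$, so that $y=\psi(h)/h$.

Let $a\in I(V')$, where $V'$ is a new space. Since $\psi$ is a map of modules, we have $a\psi(h)=h\psi(a)$ in $M(U\oplus V'\oplus\bk^n)$. So in $\cT(M)(V'\oplus\bk^n)$ we have $ay=\psi(a)\in M(V'\oplus\bk^n)$. This shows that $I\langle y\rangle\subset M$. Such elements $y$ generate $\hat M$ as a functor.
\end{proof}

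\section{Two descent theorems}\label{sec:descent}

\subsection{Descent along a birational projection}

\begin{theorem}\label{thm:birational}
Assume that all models are tame. Let $C$ be a domain whose proper quotients are stably tame. Suppose that $C$ is a graded subalgebra of a model $\hat C$, and that $I\hat C_1\subset C$ for a nonzero ideal $I$ of $C$. Then $C$ is stably tame.
\end{theorem}

\begin{proof}
Let $\Lambda$ be a model. Put $A=C\otimes\Lambda$ and $B=\hat C\otimes\Lambda$, and put $P=A_1$ and $Q=B_1$. Then $P\subset Q$, and
\begin{equation}\label{eq:denominators}
I_wQ\subset P^{w+1}\qquad\text{for all }w.
\end{equation}
Let $M$ be a finitely generated $A$-module. Modules of finite length are tame. So, after truncating and regrading, we may assume that $M$ is generated by $M_0$. Put $\tilde M=B\otimes_AM$. The kernel of $M\to\tilde M$ is torsion, because $B/A$ is. By Lemma~\ref{lem:compare}(a) we may replace $M$ with its image, and so we assume that $M\subset\tilde M$.

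Below, $c$ is a positive integer that serves as the constant for the finitely many tame modules to which we apply the definition or Lemma~\ref{lem:partial}. For $u\ge0$, let $T(u)$ be the subcomplex of the Koszul complex of $\tilde M$ given by
\[ T(u)_j=\lw^jP\otimes P^{u-j}\tilde M, \]
where $P^b\tilde M=\tilde M$ for $b\le0$. It is a complex of $B$-modules, concentrated in weights at least $u$. The usual homotopies preserve $T(u)$. So its homology is a module over $\bar B=B/PB$.

\smallskip\noindent\emph{Step 1. If $n\ge u>c(k+2)$, then the inclusion $T(n)\subset T(u)$ induces an isomorphism $\rH_j(P;M)_n\cong\rH_j(T(u))_n$ for $j\le k$.}

In weight $n$, the complex $T(n)$ is the Koszul complex of $M$. Consider
\[ G=\bigoplus_{b,e\ge0}P^bQ^{e+1}M_0/P^{b+1}Q^eM_0. \]
This is a finitely generated $A\otimes B$-module, where $A$ raises $b$ and $B$ raises $e$. It is killed by $I$, by \eqref{eq:denominators}, and so it is tame. For $v<n$, the weight $n$ part of $T(v)/T(v+1)$ is a direct summand of the part of $\lw^\bullet P\otimes G$ of grade $v$, where the grade counts $b$ and the exterior degree. By Lemma~\ref{lem:partial}, it has no homology in degrees at most $k+1$ when $v\ge u$. This proves the claim.

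\smallskip
Put $S=\Sym(Q)$.

\smallskip\noindent\emph{Step 2. If $u>c(k+2)$, then $T(2u)\otimes^{\mathrm L}_S\bar B\to T(u)\otimes^{\mathrm L}_S\bar B$ is zero on $\rH_k$.}

Let $N\cong Q$ be the space of elements $y\otimes1-1\otimes y$ in $B\otimes B$, and put $X=\tilde M\otimes\bar B$. We let $P$ and $Q$ act on $X$ through the first factor. Since $P$ kills $\bar B$, the operators in $P$ are among the operators in $N$. The Koszul resolution of the diagonal shows that $T(u)\otimes^{\mathrm L}_S\bar B$ is the total complex with terms $\lw^jP\otimes\lw^iN\otimes P^{u-j}X$. We only consider terms with $i+j\le k+2$, so that $i,j<u$. Now
\[ P^{2u-j}X\subset P^{u-j}N^{u-i}X\subset P^{u-j}X. \]
For $0\le v\le u$, let $K(v)$ be the complex with terms
\[ \lw^jP\otimes\lw^iN\otimes P^bQ^{u-j-b}N^{u-i}X,\qquad b=\max(v-j,0). \]
Then $K(0)\supset\cdots\supset K(u)$, and our map factors through $K(u)$. So it is enough to show that $\rH_k(K(u))=0$.

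The module $\bigoplus_{e,l\ge0}Q^eN^lX$ is finitely generated over the model
\[ B'=B\otimes\bk[N]\otimes(B\otimes B). \]
Here the first factor raises $e$, the second raises $l$, and the third acts on $X$. So this module is tame. By Lemma~\ref{lem:partial}, for each fixed $j$ the Koszul differential of $N$ on $K(0)$ is exact in total degrees at most $k$. Hence $\rH_k(K(0))=0$.

Next consider
\[ G'=\bigoplus_{b,e,l\ge0}P^bQ^{e+1}N^lX/P^{b+1}Q^eN^lX. \]
It is a finitely generated $A\otimes B'$-module that is killed by $I$, and so it is tame. For $0\le v<u$, the quotient $K(v)/K(v+1)$ is the part of the Koszul complex $\lw^\bullet(P\oplus N)\otimes G'$ on which $b+j=v$, $l+i=u$ and $e=u-v-1$. Its grade with respect to $P\oplus N$ is $u+v$, which exceeds $c(k+2)$. By Lemma~\ref{lem:partial}, it has no homology in degree $k+1$. So $\rH_k(K(u))$ injects into $\rH_k(K(0))=0$.

\smallskip\noindent\emph{Step 3. We have $\rH_k(P;M)_n=0$ for $n>6c(k+1)$.}

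We use induction on $k$. Put $u=c(k+2)+1$, so that $n>2u$. Consider the spectral sequence
\[ \Tor_i^S(\rH_j(T(u)),\bar B)\Longrightarrow\rH_{i+j}(T(u)\otimes^{\mathrm L}_S\bar B). \]
Its term at $(0,k)$ is $\rH_k(T(u))$, because this is a $\bar B$-module. The differentials into that term come from the positions $(i,k+1-i)$ with $i\ge2$. By Step 1 and the inductive hypothesis, $\rH_{k+1-i}(T(u))$ lies in weights at most $6c(k+2-i)$. Since $\bar B$ is tame, the $i$th term of its minimal free resolution over $S$ is generated in weights at most $c(i+1)$. So the sources of these differentials lie in weights at most
\[ 6c(k+2-i)+c(i+1)\le6c(k+1). \]
Hence $\rH_k(T(u))_n$ injects into $\rH_k(T(u)\otimes^{\mathrm L}_S\bar B)$. By Step 1, every element of $\rH_k(T(u))_n$ comes from $\rH_k(T(2u))$. By Step 2, this injection is therefore zero. So $\rH_k(P;M)_n\cong\rH_k(T(u))_n=0$, and $M$ is tame.
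\end{proof}

\subsection{Polynomial cohomology of Grassmannians}
Fix $E=\bk^{r|s}$. Consider pairs $V'\subset V$ such that $\bar V=V/V'$ has dimension $r|s$. A morphism of pairs is a linear map that preserves the subspaces. Let $\cP$ be the category of strict polynomial functors on pairs, with infinite direct sums allowed.

Putting $V=E\oplus V'$ turns an object of $\cP$ into a polynomial functor of $V'$. The operators in $\Hom(E,V')$ lower the degree in $E$. So an object of given degree has a finite filtration whose quotients are sums of the simple objects $\bS_\nu(V')\otimes\bS_\mu(\bar V)$ with $\mu_{r+1}\le s$, up to parity.

A polynomial functor of $V$ defines an object of $\cP$. Let $\Gamma$ be the right adjoint of this construction. By Yoneda's lemma, the objects
\[ \Sym(V\otimes Y^*\oplus\bar V\otimes E^*), \]
which consist of the polynomial functions on the morphisms to the pair $Y\subset E\oplus Y$, are injective cogenerators of $\cP$. The same lemma shows that $\Gamma$ takes this object to $\Sym(V\otimes(Y\oplus E)^*)$. By the Cauchy formula, the objects $\bS_\nu(V)\otimes\bS_\mu(\bar V)$ are injective cogenerators, and
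\begin{equation}\label{eq:sections}
\Gamma(\bS_\nu(V)\otimes\bS_\mu(\bar V))=\bS_\nu\otimes\bS_\mu\qquad\text{if }\mu_{r+1}\le s.
\end{equation}
It follows that $\rR\Gamma(G\otimes\cG)=G\otimes\rR\Gamma(\cG)$ for every polynomial functor $G$ of $V$.

\begin{lemma}\label{lem:sqrt}
There is a constant $c$, depending only on $r$ and $s$, with the following property. If $\cG\in\cP$ has finite length and degree at most $n$, then $\rR^j\Gamma(\cG)$ has finite length, and it vanishes for $j>c(1+\sqrt n)$.
\end{lemma}

\begin{proof}
Put $a=r+1$ and $b=s+1$. For purely even spaces $V$ and $Y$, let $H$ be the quotient of $\Sym(V\otimes Y)$ by the ideal $I_{a\times b}$ generated by the Cauchy component of the $a\times b$ rectangle. This ideal is the sum of the components whose partitions contain that rectangle \cite{DEP}. By \cite[Theorem~3.1]{RW}, each minimal syzygy of $I_{a\times b}$ has internal degree $(a+q)(b+q)+t$ and homological degree at least $q^2+2q+t$, for some $q,t\ge0$. Hence
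\begin{equation}\label{eq:RW}
\Tor_i^{\Sym(V\otimes Y)}(H,\bk)\text{ lies in degrees at most }i+ab+(a+b)\sqrt i.
\end{equation}

We may assume that $\cG$ is simple. It is then, up to parity, a summand of $\lw^m(V'\otimes Y_1)\otimes\Sym^{m'}(\bar V\otimes Y_2)$ for some even spaces $Y_1,Y_2$ and some $m\le n$. This object has an injective resolution whose $j$th term is
\[ \lw^{m-j}(V\otimes Y_1)\otimes\Sym^j(\bar V\otimes Y_1)\otimes\Sym^{m'}(\bar V\otimes Y_2). \]
Put $Y=Y_1\oplus Y_2$. By \eqref{eq:sections}, its $\rR^j\Gamma$ is the part of $\rH_{m-j}(V\otimes Y_1;H)$ of bidegree $(m,m')$ in $(Y_1,Y_2)$. This has finite length. It is also a subquotient of $\Tor_{m-j}(H,\bk)\otimes\Sym(V\otimes Y_2)$. So if it is nonzero, then $\Tor_{m-j}(H,\bk)$ is nonzero in some degree at least $m$. Now \eqref{eq:RW} gives $j\le ab+(a+b)\sqrt n$.
\end{proof}

An object $\cG$ of $\cP$ defines a quasi-coherent sheaf $\tilde\cG$ on the super Grassmannian $\Gr(V)$ of subspaces of codimension $r|s$. This construction is exact and preserves tensor products.

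\begin{lemma}\label{lem:H0}
If $V$ has even dimension greater than $r$ and odd dimension greater than $s$, then $\Gamma(\cG)(V)=\rH^0(\Gr(V),\tilde\cG)$.
\end{lemma}

\begin{proof}
Both sides are left exact, and they commute with direct sums and with tensoring by $\bS_\nu(V)$. So it is enough to treat $\cG=\bS_\mu(\bar V)$. The Grassmannian is the quotient by $\GL(E)$ of the locus of surjections in $\Hom(V,E)$. The complement of this locus has codimension at least two in the underlying reduced space. So the space of sections is
\[ \big(\Sym(V\otimes E^*)\otimes\bS_\mu(E)\big)^{\GL(E)}=\bS_\mu(V), \]
in agreement with \eqref{eq:sections}.
\end{proof}

We make no such comparison in higher cohomological degrees. Derived functors of $\Gamma$ are always taken in $\cP$.

\subsection{Descent from a Grassmannian}
Let $C$ be a domain, and let $L\subset\cT_1$ be a subobject of finite rank. Choose $E=\bk^{r|s}$ with $L\cong\cO\otimes E^*$ as an $\cO$-module. For $U\subset\VV$, put
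\[ \mathfrak b(U,V'')=\ker\big(C(U\oplus V'')\to\cT(V'')/(L)\big). \]
This is an ideal, and it is functorial in both variables. For a pair $V'\subset V$, let $\mathfrak a\subset C(V)$ be the image of $\mathfrak b(V,V')$ under the addition map $V\oplus V'\to V$. Then $C_L=C/\mathfrak a$ is an algebra in $\cP$. Viewed as a functor of $V'$, it is a quotient of $\Sigma^EC$. We call it the {\bf chart} defined by $L$. Informally, it is the locus on which the forms in $L$ vanish on $V'$.

\begin{theorem}\label{thm:grassmannian}
If $C_L$ and all proper quotients of $C$ are tame, then $C$ is tame. The same holds with ``stably tame'' in place of ``tame''.
\end{theorem}

\begin{proof}
Let $Z(V)\subset\Spec C(V)\times\Gr(V)$ be the closed subscheme defined by $\mathfrak a$. Let $\cO_V\subset\cO$ be the localization of $C(V)$ at its nilradical. We claim that, for large $V$, the map $Z(V)\to\Spec C(V)$ is an isomorphism over $\cO_V$.

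By Corollary~\ref{cor:forms}(a), for large $V$ there is a basis $\ell_i\in\partial C(V)$ of $L$ whose restrictions to $V$ are independent modulo $\fn$. Their common kernel is an $\cO_V$-point $z$ of $\Gr(V)$. The equations $\ell_i|_{V'}=0$ belong to $\mathfrak a$, and over $\cO_V$ they cut out $z$. Conversely, an element of $\mathfrak b$ lies in the ideal of $\cT$ generated by the $\ell_i$. So it vanishes in $\cO$ when its second variable is replaced with the subspace $z$. This proves the claim.

By the claim and Lemma~\ref{lem:H0}, the functor $\cG\mapsto\Gamma(\cG)_\eta$ is exact on $C_L$-modules in $\cP$. Moreover, for every $C$-module $M$, the map $M\to\Gamma(C_L\otimes_CM)$ has torsion kernel and cokernel.

Let $\Lambda$ be $\bk$ in the first case of the theorem, and a model in the second. Put $A=C\otimes\Lambda$ and $P=A_1$. Let $M$ be a finitely generated $A$-module in weights $\ge0$, and put $\cG=C_L\otimes_CM$. Take an injective resolution of $\cG$ as a graded $C_L\otimes\Lambda$-module in $\cP$, and discard the negative weights. Its terms are injective in $\cP$, because the forgetful functor has an exact left adjoint. Applying $\Gamma$ gives a complex $\cN$ of $A$-modules that computes $\rR\Gamma(\cG)$. By the previous paragraph, $\rH^j(\cN)$ is torsion for $j>0$.

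We have a spectral sequence
\[ \rR^j\Gamma(\rH_k(P;\cG))\Longrightarrow\rH_{k-j}(P;\cN). \]
As a functor of $V'$, the module $\cG$ is finitely generated over $C_L\otimes\Sigma^E\Lambda$, and so it is tame. Thus $\rH_k(P;\cG)_w$ vanishes unless $k\ge w/c-1$. It has finite length and degree $O(w+1)$ in $\cP$. By Lemma~\ref{lem:sqrt}, there is a $c'$ such that $\rH_i(P;\cN)_w$ vanishes unless
\[ i\ge w/c-c'(1+\sqrt w). \]
So $\cN$ satisfies the hypotheses of Lemma~\ref{lem:compare}(b), and $\Gamma(\cG)$ is tame. By Lemma~\ref{lem:compare}(a), so is $M$.
\end{proof}

\section{The noetherianity theorem}\label{sec:main}

\subsection{Counting bilinear forms}
Let $A$ be an algebra, and let $\Phi\subset\partial^2A$ be an $S_2$-stable submodule. If $D$ is a domain quotient of a shift $\Sigma^UA$, let $F(D)$ be the subobject of $\cT_2$, formed for $D$, that is generated by the image of $\Sigma^U\Phi$. We say that a quotient of a shift of $A$ has {\bf level at most $r$} if $F(D)$ has rank at most $r$ for all its domain quotients $D$.

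\begin{lemma}\label{lem:level}
Let $D$ be a domain quotient of a shift of $A$.
\begin{enumerate}
\item Let $L\subset\cT_1$ have finite rank. If the image of $F(D)$ in $\cT_2/(L)_2$ has rank at most $r$, then $D_L$ has level at most $r$.
\item If $F(D)$ has rank at most $r$ and $F(D)\cap\cT_1^2\ne0$, then some chart $D_L$ has level at most $r-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the matrix of values $f(w)$, where $f$ comes from $\Phi$ and $w\in V''\otimes V''$. Over $\cT(V'')/(L)$ it factors through a free module of rank at most $r$. So its minors of size $r+1$ are nilpotent modulo $\mathfrak b$. The minors of the corresponding matrix over $D_L$ are their images, and so they are nilpotent too. Now apply Corollary~\ref{cor:forms}(a) to each domain quotient of $D_L$.

(b) By Lemma~\ref{lem:support}, the intersection lies in $(L)_2$ for some $L$ of finite rank. Apply (a).
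\end{proof}

\subsection{Models are tame}
Let $\Lambda$ be a model. It is generated by the images of finitely many maps
\[ x\colon V^{\otimes a}\otimes(\Sym^2V)^{\otimes b}\otimes(\lw^2V)^{\otimes e}\longrightarrow\Lambda(V) \]
that are specializations of three-sorted maps. We regard $x$ as a form with $a$ linear slots and $b+e$ bilinear slots. Filling all slots but one gives an element of $\partial\Lambda$ or of $\partial^2\Lambda$. Let $\Psi\subset\partial\Lambda$ and $\Phi\subset\partial^2\Lambda$ be the submodules generated by these elements.

In the ring \eqref{eq:model}, the matrices of values of $\Psi$ and $\Phi$ factor through $Y$ and $Y\oplus Y$. So their minors of size greater than $2\dim Y$ are nilpotent. By Corollary~\ref{cor:forms}(a), for each domain quotient $D$ of $\Lambda$, they generate subobjects $L(D)\subset\cT_1$ and $F(D)\subset\cT_2$ of rank at most $2\dim Y$.

Fix a slot of $x$. Let $f_i$ be a basis of $L(D)$, $F(D)_+$ or $F(D)_-$, according to the type of the slot, and let $w_i$ be dual elements. Then $x(w,\ldots)=\sum f_i(w)\,x(w_i,\ldots)$. Doing this for every slot gives
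\begin{equation}\label{eq:expansion}
x\in L(D)^{\otimes a}\otimes F(D)_+^{\otimes b}\otimes F(D)_-^{\otimes e}\quad\text{in }\cT_{a+2b+2e}.
\end{equation}

\begin{lemma}\label{lem:equivariant}
The specialization of a finitely generated three-sorted module over a model is tame.
\end{lemma}

\begin{proof}
The Koszul homology is a three-sorted functor. Its vanishing in a given weight can be tested by putting $V_1=V_2=V_3=V$. So it is enough to show that a model whose generators have only linear slots is tame.

By Lemma~\ref{lem:devissage}, we need only treat a domain quotient $D$ whose proper quotients are tame. Put $L=L(D)$. By \eqref{eq:expansion}, every generator of $\Sigma^ED$ of positive degree vanishes in the chart $D_L$. So $D_L$ is generated in degree zero, and hence is tame. By Theorem~\ref{thm:grassmannian}, $D$ is tame.
\end{proof}

\begin{proposition}\label{prop:models}
Every model is tame.
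\end{proposition}

\begin{proof}
Let $\Lambda$ and $\Phi$ be as above, so that $\Lambda$ has finite level. We show by induction on $r$ that every quotient of a shift of $\Lambda$ of level at most $r$ is tame. By Lemma~\ref{lem:devissage}, we need only treat a domain $D$ whose proper quotients are tame.

If $F(D)\cap\cT_1^2\ne0$, then some chart has smaller level by Lemma~\ref{lem:level}(b). In this case $D$ is tame by induction and Theorem~\ref{thm:grassmannian}.

Suppose that $F(D)\cap\cT_1^2=0$. Apply \eqref{eq:expansion} to the model $\Sigma^U\Lambda$ of which $D$ is a quotient. Its bilinear slots give the same subobject $F(D)$. The values of the generators $x$ on $\VV\oplus V$ generate $\cT(V)$, and so $\cT$ is generated by $\cT_1$ and $F(D)$. Thus $D$ is split. Moreover, \eqref{eq:expansion} says that each $x$ is a three-sorted map into \eqref{eq:sorted}. Hence $\hat D=D$.

Let $M$ be a finitely generated $D$-module. We prove that it is tame by induction on the least $n\ge0$ with $\Delta^{n+1}M_\eta=0$. If $n=0$, then $\hat M$ is tame by Lemma~\ref{lem:equivariant}. So $M$ is tame by Proposition~\ref{prop:hull} and Lemma~\ref{lem:compare}(a).

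For $n>0$, consider $\alpha_n\colon M\to\Theta_nM$. The target is a summand of $\bV^{\otimes n}\otimes\Delta^nM$, and so it is tame by the case $n=0$. By Proposition~\ref{prop:delta}, the generic fibers of the kernel and cokernel are killed by $\Delta^n$. The cokernel is finitely generated, and hence tame by induction. So the image is tame. The kernel is therefore finitely generated, and hence tame by induction. Thus $M$ is tame.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{thm:main}
If a standard algebra has quadratic growth, then all its shifts are stably tame.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:devissage}, we need only treat a domain $C$ of quadratic growth such that all shifts of its proper quotients are stably tame. By Corollary~\ref{cor:forms}(b), we have $\cQ_3=0$. Take $L$ and $F$ as in Proposition~\ref{prop:splitting}. Let $\Psi\subset\partial C$ be the preimage of $L$, and let $\Phi\subset\partial^2C$ be the preimage of $F$. We define levels using $\Phi$.

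Let $D$ be a domain quotient of a shift of $C$. Call $D$ {\bf faithful} if no nonzero ideal of $C$ maps to zero in $D$. If $D$ is not faithful, it is a quotient of a shift of a proper quotient of $C$, and so it is stably tame.

If $D$ is faithful, then shifting and extending scalars to $D$ takes torsion $C$-modules to torsion $D$-modules. This operation commutes with $\Delta$, and it takes $\partial^nC$ to a module that surjects onto $\partial^nD$. So, using Proposition~\ref{prop:delta}(b), the following statements hold for the objects attached to $D$:
\begin{itemize}
\item[(i)] We have $\cQ_3=0$ and $\cT_2=\cT_1^2+F(D)$.
\item[(ii)] The subobject $L(D)\subset\cT_1$ generated by $\Psi$ has finite rank, and so does the image of $F(D)$ in $\cT_2/(L(D))_2$.
\end{itemize}

We first show, by induction on $r$, that every quotient of a shift of $C$ of level at most $r$ is stably tame. By Lemma~\ref{lem:devissage}, we need only treat a faithful domain $D$ whose proper quotients are stably tame. If $F(D)\cap\cT_1^2\ne0$, then $D$ is stably tame by Lemma~\ref{lem:level}(b), induction, and Theorem~\ref{thm:grassmannian}. Otherwise $D$ is split, by (i). Propositions~\ref{prop:hull} and~\ref{prop:models} then provide the hypotheses of Theorem~\ref{thm:birational}, and so $D$ is stably tame.

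Now consider $\Sigma^UC$ itself. By Lemma~\ref{lem:devissage} again, we need only treat a faithful domain quotient $D$ whose proper quotients are stably tame. By (ii) and Lemma~\ref{lem:level}(a), the chart $D_{L(D)}$ has finite level. It is therefore stably tame by the previous paragraph. By Theorem~\ref{thm:grassmannian}, so is $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
We now drop the convention that algebras and modules are graded by weight. Filter $A$ by the powers of the image of $\bk\oplus P$. The associated graded algebra $\operatorname{gr}A$ is standard. On each $\bk^{n|n}$ it has the same Krull dimension as $A$, because Krull dimension is determined by the growth of this filtration. So $\operatorname{gr}A$ is tame, by Theorem~\ref{thm:main}.

Filter a finitely generated module $M$ compatibly, starting from a generating subfunctor of finite length. If $N\subset M$ is a submodule, then $\operatorname{gr}N\subset\operatorname{gr}M$ is finitely generated, and so $N$ is finitely generated. Finally, $\Tor_i^{\Sym(P)}(M,\bk)$ is a subquotient of $\rH_i(P;\operatorname{gr}M)$. This lies in weights $O(i+1)$, and so it has finite length and degree $O(i+1)$.
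\end{proof}

\section{Some consequences of the noetherianity theorem}\label{sec:consequences}

\subsection{Subalgebras and the Artin--Rees lemma}

\begin{proof}[Proof of Theorem~\ref{intro:subalgebras}]
The ring $\Sym(Q)(\bk^{n|n})$ has $O(n^2)$ generators. Passing to a finitely generated subalgebra does not increase Krull dimension. So the subalgebra has quadratic growth, and Theorem~\ref{intro:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:artin-rees}]
Let $A$ be the algebra. By Theorem~\ref{intro:main}, the ideal $I$ is finitely generated. So the Rees algebra $\bigoplus_bI^bt^b$ is a finitely generated subalgebra of $A[t]$. It has quadratic growth, and so it is noetherian. The submodule $\bigoplus_b(N\cap I^bM)t^b$ of $\bigoplus_bI^bMt^b$ is therefore generated by its terms with $b\le c$, for some $c$.
\end{proof}

\subsection{Equations and syzygies of varieties of tensors}

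\begin{proof}[Proof of Theorem~\ref{intro:equations}]
The rings $\bk[X_n]$ are the values of a quotient $A$ of $\Sym(P)$. By \cite{draisma} (see also \cite[\S2]{spectrum}), the reduced ring $A(\bk^\infty)$ has finitely many minimal primes, and they are $\GL$-stable. So $A$ embeds in a finite product of quotients $A'$ for which $A'(\bk^\infty)$ is an integral domain.

By the shift theorem \cite[Theorem~5.1]{BDES}, each $A'$ embeds in a localized shift
\[ \Sigma^UA'[1/h]\cong R\otimes\Sym(Q), \]
where $U$ is even, $R$ is a finitely generated $\bk$-algebra, and $Q$ has finite length. The assumption $\dim X_n=O(n^2)$ forces $Q$ to have degree at most two. An embedding of polynomial functors remains an embedding on super vector spaces, and so $A$ has quadratic growth.

Apply Theorem~\ref{intro:main} to $M=A$, and evaluate on $\bk^n$. This bounds the degree of $\Tor_i$ as a polynomial functor. Since $P$ has no constant term, it also bounds the degree in the usual grading of $\Sym(P(\bk^n))$.
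\end{proof}

\begin{thebibliography}{BDES}

\bibitem[AFS]{AFS} C.~Am\'endola, J.-C.~Faug\`ere, B.~Sturmfels, Moment varieties of Gaussian mixtures, \emph{J. Algebr. Stat.} 7 (2016).

\bibitem[BDES]{BDES} A.~Bik, J.~Draisma, R.~H.~Eggermont, A.~Snowden, The geometry of polynomial representations, \emph{Int. Math. Res. Not.} (2023), no.~16, 14131--14195.

\bibitem[CW]{CW} S.-J.~Cheng, W.~Wang, \emph{Dualities and representations of Lie superalgebras}, Grad. Stud. Math. 144, Amer. Math. Soc., 2012.

\bibitem[DEP]{DEP} C.~De Concini, D.~Eisenbud, C.~Procesi, Young diagrams and determinantal varieties, \emph{Invent. Math.} 56 (1980).

\bibitem[DL]{DL} V.~Dotsenko, A.~Lopatin, Young's lattice, invariant ideals, and weak identities, arXiv:2610.36638.

\bibitem[Dr]{draisma} J.~Draisma, Topological Noetherianity of polynomial functors, \emph{J. Amer. Math. Soc.} 32 (2019), 691--707.

\bibitem[ESS]{ESS} D.~Erman, S.~V~Sam, A.~Snowden, Big polynomial rings and Stillman's conjecture, \emph{Invent. Math.} 218 (2019), 413--439.

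\bibitem[Ga]{ganapathy} K.~Ganapathy, Non-noetherian GL-algebras in characteristic two, arXiv:2408.04630.

\bibitem[Na]{nagpal} R.~Nagpal, VI-modules in non-describing characteristic, part I, arXiv:1709.07591.

\bibitem[NSS1]{NSS1} R.~Nagpal, S.~V~Sam, A.~Snowden, Noetherianity of some degree two twisted commutative algebras, arXiv:1501.06925.

\bibitem[NSS2]{NSS2} R.~Nagpal, S.~V~Sam, A.~Snowden, Noetherianity of some degree two twisted skew-commutative algebras, arXiv:1610.01078.

\bibitem[RW]{RW} C.~Raicu, J.~Weyman, The syzygies of some thickenings of determinantal varieties, arXiv:1411.0151.

\bibitem[SS1]{expos} S.~V~Sam, A.~Snowden, Introduction to twisted commutative algebras, arXiv:1209.5122.

\bibitem[SS2]{sp} S.~V~Sam, A.~Snowden, Sp-equivariant modules over polynomial rings in infinitely many variables, \emph{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem[Sn1]{delta} A.~Snowden, Syzygies of Segre embeddings and $\Delta$-modules, arXiv:1006.5248.

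\bibitem[Sn2]{spectrum} A.~Snowden, The spectrum of a twisted commutative algebra, arXiv:2002.01152.

\bibitem[Sn3]{stable} A.~Snowden, Stable representation theory: beyond the classical groups, arXiv:2109.11702.

\bibitem[We]{weyman} J.~Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge Tracts in Math. 149, Cambridge Univ. Press, 2003.

\end{thebibliography}

\end{document}
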